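\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

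\title{Blowup carries the divergence of the Gibbs measure for mass-supercritical NLS on the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Gibbs measure of the radial focusing nonlinear Schr\"odinger equation (NLS) on the unit ball is infinite, at every mass cutoff, when the power is mass-supercritical. We prove that it becomes finite once we discard the solutions that blow up before an arbitrary positive time. Consequently, Gaussian data blow up with positive probability, however small the mass. The result covers all mass-supercritical, energy-subcritical powers in dimensions $d\geq3$, including the 3D cubic equation, and all powers between cubic and quintic on the disc.
\end{abstract}

\section{Introduction}

In this paper we identify the dynamical source of the non-normalizability of focusing Gibbs measures in the mass-supercritical regime. We consider radial functions on the unit ball $\B\subset\R^d$, $d\geq2$.

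The focusing equation with Dirichlet boundary condition,
\begin{equation}\label{nls}
i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=|u|^{p-2}u,
\end{equation}
formally conserves the $L^2$ norm and the Hamiltonian
\[
H(u)=\frac12\int_\B|\nabla u|^2-U(u),\qquad U(u)=\frac1p\int_\B|u|^p .
\]
Let $e_n$ be the $L^2$-normalized radial Dirichlet eigenfunctions, with eigenvalues $z_n^2\sim n^2$. Let $\mu$ be the law of $\sum_n g_ne_n/z_n$, where the real and imaginary parts of the $g_n$ are independent standard Gaussians. The Gibbs measure $e^{-H}du$ and its partition function with cutoff $K$ are
\[
d\rho=e^{U(u)}d\mu,\qquad \Z_K=\rho\big(\|u\|_{2}\leq K\big).
\]

Lebowitz--Rose--Speer \cite{LRS} introduced these objects on the circle, and Bourgain \cite{B94} used them to construct global solutions. Oh--Sosoe--Tolomeo \cite{OST} determined exactly when $\Z_K$ is finite on the circle. On the disc, the combined work of Tzvetkov \cite{T06}, Bourgain--Bulut \cite{BB1}, Oh--Sosoe--Tolomeo \cite{OST} and Xian \cite{X} gives the following.

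\begin{theorem}[Focusing Gibbs measure on the disc]
Let $d=2$, and let $Q$ be the ground state of $-\Delta Q+Q=Q^3$ on $\R^2$.
\begin{enumerate}[(a)]
\item (Subcritical) If $p<4$, then $\Z_K<\infty$ for all $K$.
\item (Critical) If $p=4$, then $\Z_K<\infty$ exactly when $K\leq\|Q\|_{2}$.
\end{enumerate}
\end{theorem}

For $p>2+4/d$, the argument of \cite{LRS} gives $\Z_K=\infty$ for every $K>0$; see Lemma \ref{lem:div}. Later work finds the same failure in traps \cite{RSTW,DRTW} and computes rates of divergence \cite{GLLOW}. The exponent $2+4/d$ is also the one at which smooth solutions begin to blow up. Bourgain \cite{B97} (quoted in \cite[Section 1.2]{OST}) proposed that this is no coincidence: after normalization, the measure would have to live essentially on blowup data.

The obstacle to proving this is that $\mu$-typical functions have infinite kinetic energy. The virial criteria \cite{Gl,Kav,OT}, including the recent ones without symmetry \cite{Yang,LY}, require $H^1$ data. The results on rough blowup \cite{CR,FM,MMSZ} perturb the log-log solutions of the mass-critical equation on $\R^d$. We know of no earlier blowup result for a mass-supercritical power at the regularity of $\mu$.

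Throughout the paper we assume
\begin{equation}\label{range}
2+\frac4d<p<6,\qquad (d-2)p<2d .
\end{equation}
For $d\geq3$ this is the whole range between the mass-critical and energy-critical powers. A \emph{solution} on an interval $I$ is a function $u\in C(I;L^p_{rad}(\B))$ that satisfies \eqref{nls} when tested against each $e_n$. In particular, it satisfies \eqref{nls} in distributions inside $\B$. Since uniqueness is not known in the whole range \eqref{range}, we treat all solutions compatible with $\rho$ at once.

\begin{definition}\label{def}
A \emph{Gibbs solution} is a random pair $(u,T_*)$, with $T_*\in(0,\infty]$, such that:
\begin{enumerate}[(i)]
\item almost surely, $u$ is a solution on $[0,T_*)$ with constant $L^2$ norm, and if $T_*<\infty$ then $\limsup_{t\uparrow T_*}\|u(t)\|_p=\infty$;
\item $u(0)$ has law $\mu$;
\item $\E\big[e^{U(u(0))};\ T_*>t,\ u(t)\in A\big]\leq\rho(A)$ for all $t\geq0$ and all Borel sets $A\subset L^p_{rad}$.
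\end{enumerate}
\end{definition}

Condition (iii) expresses the invariance of $\rho$ when some solutions may be lost to blowup. We obtain Gibbs solutions as limits of the Galerkin scheme
\begin{equation}\label{gal}
i\partial_tu^n+\Delta u^n+\Pi_nF(u^n)=0,\qquad u^n(0)=\Pi_nu_0,\quad u_0\sim\mu,
\end{equation}
where $\Pi_n$ projects onto $e_1,\dots,e_n$. The same scheme is used for the defocusing equation in \cite{T08,BB1,BB2,BCST}.

\begin{theorem}[Main result]\label{thm:main}
Assume \eqref{range}. Gibbs solutions exist. For every $K>0$ there is $C=C(d,p,K)$ such that, for every Gibbs solution and every $T>0$,
\[
\Z_{K,T}:=\E\Big[e^{\frac1p\int_\B|u(0)|^p};\ \|u(0)\|_2\leq K,\ T_*>T\Big]\leq e^{C(1+T^{-2})}.
\]
\end{theorem}

Since $T_*>0$, we have $\Z_{K,T}\uparrow\Z_K=\infty$ as $T\downarrow0$. Thus the measure is finite on the solutions that survive any given time, and all of its infinite part lies on solutions that do not.

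\begin{corollary}\label{cor}
Assume \eqref{range} and let $K>0$. There is $C=C(d,p,K)$ such that every Gibbs solution has the following properties.
\begin{enumerate}[(a)]
\item (Blowup at every mass) For all $T>0$,
\[
\PP\big(\|u(0)\|_2\leq K,\ T_*\leq T\big)\geq e^{-C(1+T^{-2})}.
\]
For every $R$, the same lower bound holds for
\[
\liminf_{n\to\infty}\PP\Big(\|u^n(0)\|_2\leq K,\ \sup_{0\leq t\leq T}\|u^n(t)\|_p\geq R\Big).
\]
\item (Normalized measures live on blowup data) Let $\PP_{K,R}$ be the probability measure proportional to $e^{U(u(0))}d\PP$ on $\{\|u(0)\|_2\leq K,\ U(u(0))\leq R\}$. For large $R$,
\[
\PP_{K,R}\big(T_*\leq CR^{-1/2}\big)\geq1-e^{-R/4}.
\]
\item (Blowup or recurrence) Almost surely, either $T_*<\infty$, or $u(t)$ returns to a compact subset of $L^p$ at arbitrarily large times. If the global solutions form a deterministic measurable semiflow, then the restriction of $\rho$ to global data with $\|u\|_2\leq K$ is a finite invariant measure.
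\end{enumerate}
\end{corollary}

Part (b) is Bourgain's prediction.

\begin{remark}
We do not treat the mass-critical power, the circle, or $p\geq6$ on the disc. We do not prove that Gibbs solutions are unique, and none of the conclusions depends on this. We also do not decide whether global solutions have positive probability, so the invariant measure in (c) may be zero.
\end{remark}

\subsection{Strategy of the proof}
Put $\kappa=d(p-2)/2$, so that $\kappa>2$. For a smooth solution, the virial $W=\frac12\im\int\bar u\,x\cdot\nabla u$ satisfies \cite{Gl,Kav}
\[
\dot W\leq\|\nabla u\|_2^2-\kappa U=\kappa H-\Big(\frac\kappa2-1\Big)\|\nabla u\|_2^2 .
\]
Hence a solution of bounded mass that survives for time $T$ has $H\gtrsim-T^{-2}$. In finite dimensions, such states would have finite Gibbs measure. For our solutions, both sides of the inequality are meaningless.

We first replace the kinetic energy. Fix a set $\Y$ of typical samples of $\mu$, and let $D(u)$ be the squared $H^1$ distance from $u$ to $\Y$. By Gaussian isoperimetry, $e^{(1-\delta)D/2-U}$ is $\rho$-integrable, although $\rho$ is infinite. So a family of solutions of total weight $Z$ has, at every time, mean ``energy'' $(1-\delta)D/2-U$ at most $C-\log Z$. This variant of Bourgain's invariant measure argument takes the place of energy conservation.

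The main task is to replace $W$. Frequency truncation of such functionals is a familiar device \cite{CKSTT}, but a fixed truncation fails here, because the solution may concentrate below the cutoff scale and then spread out again. We let the solution choose the cutoff, separately on each dyadic annulus. At radius $r$ and frequency $N$, a sample of $\mu$ has energy about $rN$. We keep this piece of $W$ only if the energy of $u$ there, or at a higher frequency on the same annulus, is well above the typical value.

The cutoff then moves with the solution, which produces two kinds of error. The linear errors are as large as $D$. We make them small by switching each piece on over a long logarithmic range of energies; averaging of this kind appears, for other purposes, in \cite{CKSTT,Yang}. The nonlinear errors at radius $r$ have size $r^2|u|^{p-2}$. By a radial Sobolev inequality, this is sublinear in $D+U$ under \eqref{range}. The restriction $p<6$ has the same origin as in Ogawa--Tsutsumi \cite{OT}. The outcome is the virial inequality of Proposition \ref{prop:virial}, and averaging it bounds $\log Z$.

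\subsection{The outline of the paper}
Section \ref{s:pre} collects Gaussian and radial estimates. Section \ref{s:B} defines the virial functional. The linear and nonlinear parts of its time derivative are estimated in Sections \ref{s:lin} and \ref{s:nl}. Section \ref{s:ex} constructs Gibbs solutions, and Section \ref{s:main} proves the main results.

\section{Notation and preliminaries}\label{s:pre}

Functions on $\B$ are extended by zero, and $\ip{f,g}=\re\int f\bar g$. The letters $N,N',r$ denote powers of $2$. Implicit constants may depend on $d,p,K$. Dependence on the parameter $\eta$ introduced below is always displayed. We fix
\[
m=\frac{2(d-1)}{p+2},\qquad
\beta=\frac{\min\{1,\,6-p,\,2d-(d-2)p\}}{2(p+2)},\qquad
\epsilon=\frac\beta{2d},\qquad \sigma=\frac{\epsilon^2}2 .
\]
By direct computation, each of the numbers
\begin{equation}\label{exps}
m-\frac{d-2}2,\quad d-pm,\quad 2-(p-2)m,\quad 1-\frac d2+\frac dp,\quad \frac{6-p}{p+2},\quad\frac1p
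\end{equation}
is at least $\beta>0$.

\subsection{The renormalized kinetic energy}
The Cameron--Martin space of $\mu$ is $H^1_{rad,0}(\B)$, with norm $\|\nabla h\|_2$. Therefore, as a function of $s=|x|$, a sample of $\mu$ is a complex Brownian motion evaluated at time $|\mathbb S^{d-1}|^{-1}\int_s^1\tau^{1-d}d\tau$. Let $\Y$ be the set of radial functions $y$ with $y(1)=0$ and
\begin{equation}\label{holder}
|y(s)-y(s')|\leq C_0\,s^{-\frac{d-1}2}|s-s'|^{\frac12-\sigma}\qquad\text{for }0<s/2\leq s'\leq s\leq1 .
\end{equation}
By Kolmogorov's criterion and scaling, the best constant in \eqref{holder} for $s\sim2^{-j}$ has second moment $O(2^{-2j\sigma})$. So we can fix $C_0$ with $\mu(\Y)\geq\frac12$. Summing \eqref{holder} over dyadic annuli gives
\begin{equation}\label{ysize}
|y(x)|\lesssim|x|^{-\frac{d-2}2-\sigma}\leq|x|^{-m},\qquad y\in\Y .
\end{equation}
Since $pm<d$, the set $\Y$ is compact in $L^p$. Define
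\[
D(u)=\inf\big\{\|\nabla h\|_2^2:\ h\in H^1_{rad,0},\ u-h\in\Y\big\},\qquad \Lambda(u)=1+D(u)+U(u).
\]
The sublevel sets of $D$ are compact in $L^p$, and the infimum is attained when it is finite. In that case $u=y+h$ always denotes a minimizing decomposition.

\begin{lemma}\label{lem:iso}
For $0<\delta<1$,
\[
\int e^{(1-\delta)D/2-U}d\rho=\int e^{(1-\delta)D/2}d\mu\leq\frac1\delta .
\]
\end{lemma}
\begin{proof}
Borell's inequality \cite{Bor} implies that, for a set of Gaussian measure at least $\frac12$, the complement of its $t$-neighborhood in the Cameron--Martin norm has measure at most $e^{-t^2/2}$. Thus $\mu(D/2>s)\leq e^{-s}$, and we integrate this bound.
\end{proof}

We include the divergence argument of \cite{LRS} in the form we need.

\begin{lemma}\label{lem:div}
For all large $R$, we have $\rho(\|u\|_2\leq K,\ U\leq R)\geq e^{R/3}$.
\end{lemma}
\begin{proof}
Take a radial $f\in C_c^\infty(\B)$ with $\|f\|_2=K/2$, and set $f_\lambda=\lambda^{-d/2}f(\cdot/\lambda)$. Choose $\lambda$ so that $U(f_\lambda)=\lambda^{-\kappa}U(f)=3R/4$. Then $\|\nabla f_\lambda\|_2^2\sim R^{2/\kappa}=o(R)$. The symmetric set $\mathcal O=\{\|v\|_2\leq K/2,\ \|v\|_p\leq1\}$ has positive measure, and the Cameron--Martin formula gives $\mu(f_\lambda+\mathcal O)\geq e^{-\|\nabla f_\lambda\|_2^2/2}\mu(\mathcal O)$. On $f_\lambda+\mathcal O$ we have $\|u\|_2\leq K$ and $R/2\leq U\leq R$.
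\end{proof}

\subsection{Radial bounds}
\begin{lemma}\label{lem:rad}
Suppose $D(u)<\infty$ and $\|u\|_2\leq K$. Then, for $x\in\B$ and $0<\ell\leq1$,
\begin{equation}\label{rad}
|x|^2|u(x)|^{p-2}\lesssim|x|^\beta\Lambda^{1-\beta},\qquad
\int_{|x|\leq\ell}|u|^p\lesssim\ell^\beta\Lambda^2,\qquad
\int_{|x|\geq1/20}|u|^p\lesssim\Lambda^{1-\beta}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\|h\|_p^p\lesssim1+U$, so
\[
|h(s)|^{\frac{p+2}2}\lesssim\int_s^1|h|^{\frac p2}|h'|\,d\tau\lesssim s^{1-d}\|h\|_p^{p/2}\|\nabla h\|_2\lesssim s^{1-d}\Lambda .
\]
With \eqref{ysize}, this gives $|u(x)|\lesssim\Lambda^{2/(p+2)}|x|^{-m}$. The first two bounds follow from \eqref{exps}. The third follows from the first and $\|u\|_2\leq K$.
\end{proof}

\subsection{The local virial identity}
For a real, smooth, compactly supported vector field $a$, let
\[
\A_a=a\cdot\nabla+\tfrac12\dv a,\qquad W_a(v)=\tfrac12\ip{\A_av,iv}=\tfrac12\im\int\bar v\,a\cdot\nabla v .
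\]
The operator $\A_a$ is antisymmetric. Suppose $a=\phi x$ with $\phi$ radial, and $v$ is a smooth radial solution of $i\partial_tv+\Delta v+G=0$ near the support of $\phi$. Then $\frac d{dt}W_a(v)=\ip{\A_av,i\partial_tv}$, and integration by parts yields
\begin{equation}\label{vir}
\frac d{dt}W_a(v)=\int(\phi+x\cdot\nabla\phi)|\nabla v|^2-\frac14\int\Delta\dv(\phi x)\,|v|^2-\ip{\A_av,G}.
\end{equation}

\section{A virial functional for rough solutions}\label{s:B}

\subsection{Cells in phase space}
Fix a real radial $\psi\in C_c^\infty(\{|x|<\frac1{200}\})$ of mean zero, normalized so that $\int_0^\infty\hat\psi(\ell\xi)^2\frac{d\ell}\ell=1$ for $\xi\neq0$. Define $\Phi$ by
\[
\hat\Phi(\xi)=\int_1^\infty\hat\psi(\ell\xi)^2\frac{d\ell}\ell=1-\int_0^1\hat\psi(\ell\xi)^2\frac{d\ell}\ell .
\]
These two formulas show that $\Phi$ is smooth, has integral $1$, and is supported in $|x|\leq\frac1{100}$. Write $f_\ell=\ell^{-d}f(\cdot/\ell)$ for $f=\psi,\Phi$, and set
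\[
S_Nu=\Phi_{1/N}*u,\qquad P_Nu=(\psi_\ell*u)_{1/N\leq\ell\leq2/N}.
\]
We regard $P_Nu$ as a function with values in $L^2(d\ell/\ell)$. Then
\[
P_N^*P_N=S_N-S_{N/2},\qquad \sum_N\|P_Nf\|_2^2\leq\|f\|_2^2 .
\]
Let $\kk_Nu=(NP_Nu,\nabla P_Nu,\nabla S_Nu)$. The kernel of $\kk_N$ has mean zero, so for every constant $c$,
\begin{equation}\label{kbound}
|\kk_Nf(x)|+N^{-1}|\nabla\kk_Nf(x)|\lesssim N^{d+1}\int_{|z|\leq\frac1{100N}}|f(x-z)-c|\,dz .
\end{equation}

Let $\chi$ be smooth, radial and nonincreasing, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. Put $\chi_r=\chi(\cdot/r)$, and fix an integer $M\geq1/\epsilon$. A \emph{cell} is a pair $q=(N,r)$ with $\frac1N\leq r\leq\frac1{16}$. It is \emph{central} if $r=\frac1N$. Define
\[
\begin{array}{llll}
\phi_q=\chi_r, & \omega_q=\chi_{4r}^M, & \Omega_q=\{|x|\leq9r\} & \text{if $q$ is central},\\[3pt]
\phi_q=\chi_r-\chi_{r/2},\quad & \omega_q=(\chi_{4r}-\chi_{r/8})^M,\quad & \Omega_q=\{r/9\leq|x|\leq9r\}\quad & \text{otherwise}.
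\end{array}
\]
Note that $\omega_q=1$ on the support of $\phi_q$, and that $\sum_r\phi_{N,r}=\chi_{1/16}$ for each $N\geq16$. All convolutions evaluated on $\Omega_q$ stay away from $\partial\B$. To each cell we attach two energies and a reference level:
\begin{gather*}
E_q(u)=\int\omega_q|\kk_Nu|^2,\qquad \theta_q=rN^{1+\epsilon},\\
O_q(u)=\int_{\Omega_q}\Big(N^2|P_Nu|^2+|\nabla P_Nu|^2+N^{-2}|\nabla\kk_Nu|^2\Big).
\end{gather*}
The quantity $E_q$ sees all frequencies up to $N$, whereas $O_q$ is concentrated at frequencies near $N$.

\begin{lemma}\label{lem:cell}
Let $u=y+h$, and put $D_r=\int_{|x|\leq10r}\frac{|x|}r|\nabla h|^2$. Then $\sum_rD_r\lesssim D$, and
\begin{gather}
\int_{\Omega_q}\big(|\kk_Ny|^2+N^{-2}|\nabla\kk_Ny|^2\big)\lesssim rN^{1+2\sigma}\leq\theta_q,\label{cy}\\
\int_{\Omega_q}|\kk_Nh|^2\lesssim D_r,\qquad \sum_qO_q(h)\lesssim D.\label{ch}
\end{gather}
\end{lemma}
\begin{proof}
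The bound on $\sum_rD_r$ is a geometric sum. For \eqref{cy}, combine \eqref{kbound} with \eqref{holder} if $q$ is not central. If $q$ is central, take $c=0$ and use the first inequality in \eqref{ysize}.

By \eqref{kbound} and Poincar\'e's inequality, $|\kk_Nh(x)|$ is bounded by a constant times the average of $|\nabla h|$ over the ball of radius $\frac1{100N}$ about $x$. This gives the first bound in \eqref{ch} for noncentral cells. For a central cell, the integral is at most
\[
Cr^{-d}\Big(\int_{|x|\leq10r}|\nabla h|\Big)^2\leq Cr^{-d}D_r\int_{|x|\leq10r}\frac r{|x|}\,dx\lesssim D_r .
\]
Finally, the sets $\Omega_{N,r}$ have bounded overlap for fixed $N$. The multipliers in $O_q$ are $O\big(|\xi|\min(|\xi|/N,N/|\xi|)\big)$, so Plancherel's theorem gives the last bound.
\end{proof}

\subsection{The functional}
Let $\eta>0$ be small and put $\Gamma=\eta^{-1}e^{2/\eta}$. Choose a smooth nondecreasing function $\Psi$ such that
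\[
\Psi=0\text{ on }[0,\eta^{-1}],\qquad\Psi=1\text{ on }[\Gamma,\infty),\qquad s\Psi'(s)\leq\eta .
\]
Fix a dyadic number $n\geq16$. For cells with $N\leq n$, define
\[
Y_q=\max_{N\leq N'\leq n}\frac{E_{N',r}(u)}{\theta_{N',r}},\qquad W_q=W_{\phi_qx}(P_Nu),\qquad
B_n(u)=\sum_{q:\,N\leq n}\Psi(Y_q)W_q .
\]
We call such a cell \emph{active} if $Y_q>\eta^{-1}$, and \emph{cold} if $Y_q<\Gamma$. A cell may be both.

\begin{proposition}[Virial inequality]\label{prop:virial}
Given $\delta>0$, there are $\eta,C,b>0$, independent of $n$, with the following property. Let $u$ be a solution on $[0,T]$ with $\|u(t)\|_2\leq K$. Then $B_n(u(t))$ is Lipschitz in $t$, and for almost every $t$ with $D(u(t))<\infty$,
\[
|B_n|\leq C\sqrt D,\qquad \frac d{dt}B_n\leq(1+\delta)D-(\kappa-\delta)U+C+\frac{C\Lambda^b}n .
\]
\end{proposition}

The proof ends in Section \ref{s:nl}. Until then we work at a fixed time with $D<\infty$, and we write $F=F(u)$. Let $N_*$ be the smallest dyadic number that is at least $16\Lambda^{1/\epsilon}$. Then
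\begin{equation}\label{Nstar}
N_*^{-\beta}\leq\Lambda^{-2},\qquad N_*^{2\sigma}\lesssim\Lambda^\epsilon .
\end{equation}

\begin{lemma}\label{lem:act}
Let $\eta$ be small. If $N\geq N_*$, then $E_q\leq\eta^{-1}\theta_q$, so no such cell is active. Moreover,
\[
\sum_{\rm active}\theta_q\lesssim\eta D,\qquad\sum_{\rm active}O_q\lesssim D,\qquad
\Sigma:=\sum_{\rm active}\big(\theta_q\min(Y_q,\Gamma)\,O_q\big)^{1/2}\lesssim\eta^{-1/2}D .
\]
\end{lemma}
\begin{proof}
Lemma \ref{lem:cell} gives $E_q\leq C_1(D_r+\theta_q)$. For $N\geq N_*$ we have $\theta_q\geq N^\epsilon\geq\Lambda\gtrsim D_r$, which proves the first claim.

If $q$ is active, then $\eta^{-1}\theta_{N',r}<C_1(D_r+\theta_{N',r})$ for some $N'\geq N$. Hence $\theta_q\leq2C_1\eta D_r$. Summing first the geometric series in $N$, and then over $r$, gives the first estimate. The second follows from it, because $O_q(u)\lesssim O_q(h)+\theta_q$.

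For an active cell we also have $\theta_qY_q\leq C_1(D_r+\theta_q)\lesssim D_r$. Therefore
\[
\sum_{\rm active}\theta_q\min(Y_q,\Gamma)\lesssim\sum_r\ \sum_{N:\,\theta_{N,r}\leq D_r}\min(D_r,\Gamma\theta_{N,r})\lesssim D\log\Gamma\lesssim\eta^{-1}D .
\]
The bound on $\Sigma$ follows by Cauchy--Schwarz.
\end{proof}

From the definition of $W_q$,
\begin{equation}\label{Wq}
|W_q|\lesssim\frac rNE_q,\qquad |W_q|\lesssim\|\phi_q^{1/2}P_Nu\|_2\,O_q^{1/2}.
\end{equation}
Since $\sum_q\|\phi_q^{1/2}P_Nu\|_2^2\leq K^2$, Lemma \ref{lem:act} yields $|B_n|\lesssim\sqrt D$.

On $\Omega_q$, the functions $P_Nu$ and $\kk_Nu$ are smooth in $x$ and $C^1$ in $t$. They solve the linear Schr\"odinger equation with forcing $P_NF$ and $\kk_NF$, respectively. So $B_n(u(t))$ is Lipschitz, and by \eqref{vir} its derivative is almost everywhere $\mathrm I+\mathrm{II}+\mathrm{III}$, where
\begin{align*}
\mathrm I&=\sum_q\Psi(Y_q)\int\Big((\phi_q+x\cdot\nabla\phi_q)|\nabla P_Nu|^2-\frac14\Delta\dv(\phi_qx)|P_Nu|^2\Big),\\
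\mathrm{II}&=\sum_q\Psi'(Y_q)\,\dot Y_q\,W_q,\\
\mathrm{III}&=-\sum_q\Psi(Y_q)\ip{\A_{\phi_qx}P_Nu,P_NF}.
\end{align*}
We measure the effect of the nonlinearity on a cell by
\begin{equation}\label{Nq}
\NN_q=\frac rN\int\omega_q|\kk_Nu|\,|\kk_NF|,\qquad\text{so that}\quad|\ip{\A_{\phi_qx}P_Nu,P_NF}|\lesssim\NN_q .
\end{equation}

\section{Linear part: flux and switching}\label{s:lin}

\begin{lemma}\label{lem:I}
We have $\mathrm I\leq(1+C\sqrt\eta)D+C$.
\end{lemma}
\begin{proof}
Write $\Psi_{N,r}=\Psi(Y_{N,r})$ and $\zeta_N=\sum_r\Psi_{N,r}\phi_{N,r}$, so that $0\leq\zeta_N\leq1$. The terms with no derivative on the cutoffs satisfy
\begin{align*}
\sum_N\int\zeta_N|\nabla P_Nu|^2&\leq(1+\sqrt\eta)\sum_N\|\nabla P_Nh\|_2^2+C\eta^{-1/2}\sum_{\rm active}\theta_q\\
&\leq(1+C\sqrt\eta)D,
\end{align*}
by \eqref{cy} and Lemma \ref{lem:act}. For the remaining terms, sum by parts:
\[
\zeta_N=\Psi_{N,1/16}\,\chi_{1/16}+\sum_{1/N\leq r<1/16}(\Psi_{N,r}-\Psi_{N,2r})\chi_r .
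\]
Since $x\cdot\nabla\chi\leq0$, the derivatives of $\chi_{1/16}$ contribute at most $C\sum_N\|P_Nu\|_2^2\leq CK^2$. Since $r^{-1}\leq N$, the derivatives of the other $\chi_r$ contribute at most a constant times
\[
\sum_{N,r}|\Psi_{N,r}-\Psi_{N,2r}|\,I_{N,r},\qquad I_{N,r}=\int_{r\leq|x|\leq2r}\big(|\nabla P_Nu|^2+N^2|P_Nu|^2\big).
\]

Consider a nonzero term. Label the cells $(N,r)$ and $(N,2r)$ as $q^\pm$, with $Y_{q^+}>Y_{q^-}$. Then $q^+$ is active and $q^-$ is cold. Both weights $\omega_{q^\pm}$ equal $1$ on $r\leq|x|\leq2r$, so
\[
I_{N,r}\leq(E_{q^-}O_{q^+})^{1/2}\leq(2\theta_{q^+}Y_{q^-}O_{q^+})^{1/2}.
\]
On the other hand,
\[
|\Psi_{N,r}-\Psi_{N,2r}|\leq\eta\log\frac{\min(Y_{q^+},\Gamma)}{Y_{q^-}}\leq2\eta\Big(\frac{\min(Y_{q^+},\Gamma)}{Y_{q^-}}\Big)^{1/2}.
\]
Each cell plays the role of $q^+$ at most twice. Thus the sum is $O(\eta\Sigma)=O(\sqrt\eta D)$.
\end{proof}

\begin{lemma}\label{lem:II}
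We have $|\mathrm{II}|\lesssim\sqrt\eta\,D+\sum\NN_q$, where the sum is over the cells that are both active and cold.
\end{lemma}
\begin{proof}
With $g=\kk_Nu$,
\[
\dot E_q=2\int\nabla\omega_q\cdot\im(\bar g\nabla g)-2\int\omega_q\im(\bar g\,\kk_NF).
\]
As $|\nabla\omega_q|\lesssim r^{-1}\omega_q^{1/2}$, we obtain
\begin{equation}\label{Edot}
\frac rN|\dot E_q|\lesssim(E_qO_q)^{1/2}+\NN_q .
\end{equation}
Suppose $\Psi'(Y_q)\neq0$, and let $q'=(N',r)$ attain the maximum that defines $Y_q$. Then $Y_{q'}=Y_q=E_{q'}/\theta_{q'}$, so $q'$ is both active and cold. Wherever $Y_q$ is differentiable in time, $\dot Y_q=\dot E_{q'}/\theta_{q'}$. By \eqref{Wq} and $E_q\leq\theta_qY_q$,
\[
|\Psi'(Y_q)\dot Y_qW_q|\lesssim\eta\,\frac rN\,\frac{\theta_q}{\theta_{q'}}|\dot E_{q'}|=\eta\Big(\frac N{N'}\Big)^\epsilon\frac r{N'}|\dot E_{q'}| .
\]
For fixed $q'$, the sum over $N\leq N'$ is geometric. Now apply \eqref{Edot} to $q'$, use $E_{q'}=\theta_{q'}\min(Y_{q'},\Gamma)$, and sum over $q'$. The first term of \eqref{Edot} contributes $O(\eta\Sigma)=O(\sqrt\eta D)$.
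\end{proof}

\section{Nonlinear part}\label{s:nl}

\subsection{Cold cells}
\begin{lemma}\label{lem:cold}
Suppose $n\geq N_*$. If $q$ is cold and $N\leq N_*$, then $\NN_q\lesssim_\eta\Lambda^{1-\beta/2}$.
\end{lemma}
\begin{proof}
By the definition of a cold cell and Lemma \ref{lem:act},
\begin{equation}\label{cold}
E_{N',r}\leq\Gamma\theta_{N',r}\qquad\text{for all }N'\geq N .
\end{equation}
We also have $\NN_q\leq\frac rNE_q^{1/2}\|\omega_q^{1/2}\kk_NF\|_2$.

\medskip\noindent\textbf{When $Nr\leq\Lambda^\epsilon$:} Young's and H\"older's inequalities give
\[
\|\omega_q^{1/2}\kk_NF\|_2\lesssim N^{1+d/2}\int_{|x|\leq9r}|u|^{p-1}\lesssim N^{1+d/2}r^{d/p}\Lambda^{1-1/p}.
\]
Since $\theta_q=(Nr)^{1+\epsilon}r^{-\epsilon}$, it follows from \eqref{cold} and \eqref{exps} that
\[
\NN_q\lesssim_\eta(Nr)^d\,r^{1-\frac d2+\frac dp-\frac\epsilon2}\Lambda^{1-\frac1p}\leq\Lambda^{1-\beta+d\epsilon}=\Lambda^{1-\beta/2}.
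\]

\medskip\noindent\textbf{When $Nr>\Lambda^\epsilon$:} The cell is not central, so $\omega_{N',r}=\omega_q$ for all $N'\geq N$. We claim that
\begin{equation}\label{better}
E_{N',r}\lesssim_\eta r(N')^{1+2\sigma}(\Lambda/r)^\epsilon\qquad\text{for all }N'\geq N .
\end{equation}
If $N'r\leq\Lambda$, this follows from \eqref{cold}. Otherwise, Lemma \ref{lem:cell} gives $E_{N',r}\lesssim\Lambda+r(N')^{1+2\sigma}\lesssim r(N')^{1+2\sigma}$.

Let $V_r$ be the supremum of $|u|^{p-2}$ over $r/10\leq|x|\leq10r$. By \eqref{rad}, $V_r\lesssim r^{\beta-2}\Lambda^{1-\beta}$. For $x$ in the support of $\omega_q$, we apply \eqref{kbound} to $F$ with $c=F(S_Nu(x))$. Here
\[
|F(u(x-z))-c|\lesssim V_r|u(x-z)-S_Nu(x)|,
\]
and
\[
u(x-z)-S_Nu(x)=-\int_0^1z\cdot\nabla S_Nu(x-sz)\,ds+\sum_{N'>N}P_{N'}^*P_{N'}u(x-z).
\]
The integral is bounded by $C/N$ times an average of $|\kk_Nu|$. Each term of the series is bounded by $C/N'$ times an average of $|\kk_{N'}u|$. All these averages are over points within $\frac1{50N}$ of $x$. Minkowski's inequality therefore gives
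\[
\|\omega_q^{1/2}\kk_NF\|_2\lesssim V_r\sum_{N'\geq N}\frac N{N'}\sup_{|z|\leq\frac1{50N}}\Big(\int\omega_q(x+z)|\kk_{N'}u(x)|^2dx\Big)^{1/2}.
\]

The weight $\omega_q$ is the $M$th power of a function with Lipschitz constant $O(1/r)$. Hence, for such $z$,
\[
\omega_q(x+z)\lesssim\omega_q(x)+(Nr)^{-M}\mathbf 1_{\Omega_q}(x)\leq\omega_q(x)+\Lambda^{-1}\mathbf 1_{\Omega_q}(x).
\]
By Lemma \ref{lem:cell}, the integral above is $O\big(E_{N',r}+r(N')^{1+2\sigma}\big)$. We insert \eqref{better}, sum over $N'$, and use \eqref{Nstar} to conclude that
\[
\NN_q\lesssim_\eta r^2V_r\,N^{2\sigma}(\Lambda/r)^\epsilon\lesssim r^{\beta-\epsilon}\Lambda^{1-\beta+2\epsilon}\leq\Lambda^{1-\beta/2}.\qedhere
\]
\end{proof}

\subsection{Recovering the potential energy}
The next lemma writes the truncation error in terms of increments of $u$, in the spirit of Constantin--E--Titi \cite{CET}.

\begin{lemma}\label{lem:pot}
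Let $a=\chi_{1/16}\,x$. Then
\[
\sum_{16\leq N\leq N_*}\ip{\A_aP_Nu,P_NF}=\kappa U+O(\Lambda^{1-\beta/2}).
\]
\end{lemma}
\begin{proof}
Let $J_\ell$ denote convolution with $\psi_\ell$. The sum equals $\int_{1/N_*}^{1/8}\ip{J_\ell\A_aJ_\ell u,F}\frac{d\ell}\ell$, and
\[
J_\ell\A_aJ_\ell=\tfrac12(J_\ell^2\A_a+\A_aJ_\ell^2)-\tfrac12[J_\ell,[J_\ell,\A_a]] .
\]
If $a$ were affine, $[J_\ell,\A_a]$ would be a convolution operator, and the double commutator would vanish. At a given point $x$, we may therefore subtract from $a$ its first-order Taylor polynomial. This shows that the kernel of the double commutator is $O(\ell^{1-d})$, and that it is supported where $|x-x'|\leq\ell/100$ and $|x|,|x'|\geq\frac1{20}$. By \eqref{rad}, its total contribution is $O(\int_{|x|\geq1/20}|u|^p)=O(\Lambda^{1-\beta})$.

What remains is $\ip{(\K_{N_*}-\K_8)u,F}$, where $\K_N=\frac12(S_N\A_a+\A_aS_N)$. The operator $\K_N$ has the real antisymmetric kernel
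\[
k(x,x')=\frac{a(x)+a(x')}2\cdot(\nabla\Phi_{1/N})(x-x')+\frac{\dv a(x)-\dv a(x')}4\,\Phi_{1/N}(x-x').
\]
For $N=8$ this kernel is bounded, so $|\ip{\K_8u,F}|\lesssim\|u\|_1\|F\|_1\lesssim\Lambda^{1-\beta}$.

Now let $N=N_*$. We use the elementary estimate
\[
(|z|^{p-2}-|w|^{p-2})\re(z\bar w)=\frac{p-2}p(|z|^p-|w|^p)+O\big((|z|^{p-2}+|w|^{p-2})|z-w|^2\big).
\]
It holds because $0\leq|z||w|-\re(z\bar w)\leq\frac12|z-w|^2$, and because $s(1-s^{p-2})-\frac{p-2}p(1-s^p)$ vanishes together with its derivative at $s=1$. Using the antisymmetry of $k$ twice, we obtain
\[
\ip{\K_Nu,F}=\frac{p-2}p\int|u|^p\,\K_N1+O(\mathcal R),
\]
where
\[
\mathcal R=\iint|k(x,x')|\big(|u(x)|^{p-2}+|u(x')|^{p-2}\big)|u(x)-u(x')|^2\,dx\,dx' .
\]
The function $\K_N1=\frac14(\dv a+S_N\dv a)$ is bounded, and it equals $d/2$ for $|x|\leq\frac1{20}$. So the first term is $\kappa U+O(\Lambda^{1-\beta})$.

To estimate $\mathcal R$, note that $|k|\lesssim N^d(1+N|x|)$, and that $k$ is supported where $|x-x'|\leq\frac1{100N}$ and $|x|\leq\frac17$. The region $|x|\leq1/N$ contributes $O(\int_{|x|\leq2/N}|u|^p)=O(1)$, by \eqref{rad} and \eqref{Nstar}. For $r\geq1/N$ and $|z|\leq\frac1{100N}$, the decomposition $u=y+h$ and \eqref{holder} give
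\[
\int_{r\leq|x|\leq2r}|u(x)-u(x-z)|^2dx\lesssim N^{-2}D+rN^{-1+2\sigma}.
\]
By \eqref{rad}, this annulus contributes at most a constant times $r^\beta\Lambda^{1-\beta}\big(D/(Nr)+N^{2\sigma}\big)$. Summing over $r$ and using \eqref{Nstar}, we get
\[
\mathcal R\lesssim1+\Lambda^{1-\beta}\big(DN^{-\beta}+N^{2\sigma}\big)\lesssim\Lambda^{1-\beta/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:virial}}
The Lipschitz property and the bound on $|B_n|$ were proved in Section \ref{s:B}.

Suppose first that $n\geq N_*$. Only cells with $N\leq N_*$ are active, so
\[
\mathrm{III}=-\sum_{16\leq N\leq N_*}\ip{\A_aP_Nu,P_NF}+\sum_{q:\,N\leq N_*}\big(1-\Psi(Y_q)\big)\ip{\A_{\phi_qx}P_Nu,P_NF}.
\]
The last sum involves only cold cells, and there are $O(\log^2(2\Lambda))$ cells with $N\leq N_*$. Combining \eqref{Nq} with Lemmas \ref{lem:I}, \ref{lem:II}, \ref{lem:cold} and \ref{lem:pot}, we find
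\[
\frac d{dt}B_n\leq(1+C\sqrt\eta)D-\kappa U+C_\eta\Lambda^{1-\beta/3}.
\]
Choose $\eta$ so that $C\sqrt\eta\leq\delta/2$. Then bound the last term by $\frac\delta2\Lambda+C$.

If $n<N_*$, we keep Lemmas \ref{lem:I} and \ref{lem:II}, and use the crude bound
\[
\NN_q\leq N^{-1}\|\kk_Nu\|_2\|\kk_NF\|_2\lesssim n^{1+d/2}\Lambda
\]
on each of the $O(n)$ cells. This gives $\frac d{dt}B_n\leq(1+\delta)D-\kappa U+Cn^{2+d/2}\Lambda$. Since $n\lesssim\Lambda^{1/\epsilon}$, the last term is $O(\Lambda^b/n)$ with $b=1+(3+d/2)/\epsilon$. \qed

\section{Construction of Gibbs solutions}\label{s:ex}

We adapt the compactness method of \cite{AC,BTT} to solutions with a finite lifespan. The flow \eqref{gal} is global and conserves the $L^2$ norm. By Liouville's theorem it preserves $d\rho_n=e^Ud\mu_n$, where $\mu_n$ is the law of $\Pi_nu_0$. For integers $R\geq1$, let
\[
\tau_R^n=\inf\{t\geq0:\|u^n(t)\|_p\geq R\},\qquad u^n_R(t)=u^n(\min(t,\tau^n_R)).
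\]

\begin{lemma}\label{lem:tight}
For each $R$, the laws of $u^n_R$ are tight in $C([0,\infty);L^p)$.
\end{lemma}
\begin{proof}
Choose $p_1>p$ with $(d-2)p_1<2d$. By the Brownian representation, $\|u_0\|_{p_1}$ has all moments. The same holds for $\|\Pi_nu_0\|_{p_1}$, uniformly in $n$, because $\Pi_nu_0$ is a conditional expectation of $u_0$. Also $\E\|(1-\Pi_N)u_0\|_2^j\lesssim_jN^{-j/2}$. By interpolation, there is $c_0\in(0,1)$ such that
\begin{equation}\label{mom}
\E\|(\Pi_n-\Pi_N)u_0\|_p^j\lesssim_jN^{-2c_0j},\qquad N\leq n\leq\infty,\quad j\geq1 .
\end{equation}
In particular, $\mu_n\to\mu$ weakly on $L^p$. This settles the event $\tau^n_R=0$, on which the path is constant.

Assume $\tau^n_R>0$ and fix $T$. For $t\leq\tau^n_R$, the equation and the bound $\|e_k\|_p\lesssim k$ give $\|\partial_t\Pi_Nu^n\|_p\leq C_RN^4$. Let $\Delta_N=\Pi_{2N}-\Pi_N$, with $N$ large. Suppose $\|\Delta_Nu^n(t)\|_p\geq2N^{-c_0}$ for some $t\leq\min(T,\tau^n_R)$. Then at some time $s\in N^{-5}\mathbb Z\cap[0,t]$ we have both $\|\Delta_Nu^n(s)\|_p\geq N^{-c_0}$ and $\|u^n(s)\|_p\leq R$. Since $\mu_n\leq\rho_n$ and $\rho_n$ is invariant, this event has probability at most
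\[
(1+TN^5)\,e^{R^p}\mu_n\big(\|\Delta_Nu\|_p\geq N^{-c_0}\big)\leq C_{R,T}N^{-1},
\]
by \eqref{mom} with $j$ large. So, outside an event of probability $C_{R,T}/N_1$, we have $\|(1-\Pi_N)u^n_R(t)\|_p\lesssim N^{-c_0}$ for all dyadic $N\geq N_1$ and all $t\leq T$. Together with the Lipschitz bound on $\Pi_Nu^n_R$, the Arzel\`a--Ascoli theorem gives tightness.
\end{proof}

\begin{proposition}\label{prop:ex}
Every subsequence of $(u^n)$ has a further subsequence with the following property. On a suitable probability space, it converges almost surely to a Gibbs solution, locally uniformly on $[0,T_*)$ with values in $L^p$.
\end{proposition}
\begin{proof}
Apply the theorems of Prokhorov and Skorokhod to the family $(u^n_R,\tau^n_R)_{R\geq1}$, where $\tau^n_R\in[0,\infty]$. We obtain almost sure limits $(u_R,\tau_R)$. They satisfy $\tau_R\leq\tau_{R+1}$, and $u_R=u_{R+1}$ on $[0,\tau_R]$. If $R>\|u_R(0)\|_p$ and $\tau_R<\infty$, then $\|u_R(\tau_R)\|_p=R$. Hence, for large $R$, the times $\tau_R$ are positive, and strictly increasing as long as they are finite.

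Put $T_*=\lim_R\tau_R$ and $u=u_R$ on $[0,\tau_R]$. Then $u^n\to u$ in $C([0,t];L^p)$ for each $t<T_*$. Properties (i) and (ii) of Definition \ref{def} follow. For (iii), let $f\geq0$ be bounded and continuous on $L^p$, with bounded support. Fatou's lemma and the invariance of $\rho_n$ give
\[
\E\big[e^{U(u(0))}f(u(t));\ T_*>t\big]\leq\liminf_n\int f\,d\rho_n=\int f\,d\rho .
\]
The inequality extends to Borel sets by regularity, since $\rho$ is finite on bounded sets.
\end{proof}

\section{Proof of the main result}\label{s:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence is Proposition \ref{prop:ex}. Now let $(u,T_*)$ be any Gibbs solution. Restrict the measure $e^{U(u(0))}d\PP$ to the event
\[
\Big\{\|u(0)\|_2\leq K,\ \ T_*>T,\ \ \sup_{0\leq t\leq T}U(u(t))\leq R\Big\}.
\]
Its total weight $Z$ is finite, and $Z\uparrow\Z_{K,T}$ as $R\to\infty$. We may assume $Z>0$. Let $\hat\E$ denote expectation for the normalized measure.

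By Definition \ref{def}(iii), for $t\leq T$ the law of $u(t)$ under this measure is at most $Z^{-1}\mathbf 1_{\{U\leq R\}}\rho$. By Lemma \ref{lem:iso}, every moment of $\Lambda(u(t))$ is then bounded uniformly in $t$. In particular, almost surely $D(u(t))<\infty$ for almost every $t$. The same lemma and Jensen's inequality give
\begin{equation}\label{jensen}
\hat\E\Big[\frac{1-\delta}2D(u(t))-U(u(t))\Big]\leq\log\frac1{\delta Z}.
\end{equation}

Because $\kappa>2$, we can fix $\delta$ so that $2c:=\frac12(\kappa-\delta)(1-\delta)-(1+\delta)>0$. Proposition \ref{prop:virial} then reads
\[
\frac d{dt}B_n\leq(\kappa-\delta)\Big(\frac{1-\delta}2D-U\Big)-2cD+C+\frac{C\Lambda^b}n .
\]
Let $\varphi(t)=\sin(\pi t/T)$. The function $\varphi^2B_n$ vanishes at $0$ and $T$, and $2|\varphi\varphi'B_n|\leq c\varphi^2D+C(\varphi')^2$. We integrate $\frac d{dt}(\varphi^2B_n)$ over $[0,T]$, take expectations, apply \eqref{jensen}, and let $n\to\infty$. After division by $\int_0^T\varphi^2=T/2$, we get
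\begin{equation}\label{final}
\frac{2c}T\int_0^T\varphi^2\,\hat\E D(u(t))\,dt+(\kappa-\delta)\log Z\leq C(1+T^{-2}).
\end{equation}
The constant depends neither on $R$ nor on the Gibbs solution. Letting $R\to\infty$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm:main} and Lemma \ref{lem:div}, for large $R$,
\begin{equation}\label{ratio}
\PP_{K,R}(T_*>T)\leq\exp\big(C(1+T^{-2})-R/3\big).
\end{equation}
Taking $T$ to be a large multiple of $R^{-1/2}$ proves (b).

For (a), take $R$ to be a large multiple of $1+T^{-2}$, so that \eqref{ratio} is at most $\frac12$. On the event that carries $\PP_{K,R}$, the weight $e^{U(u(0))}$ is at most $e^R$. Hence
\[
\PP\big(\|u(0)\|_2\leq K,\ T_*\leq T\big)\geq\tfrac12e^{R/3}e^{-R},
\]
which is the first claim. For the second, choose a subsequence along which the lower limit is attained. Apply Proposition \ref{prop:ex} to it, and use the first claim with $K/2$ and $T/2$. On the resulting event, for any given level $R$ and all large $n$, we have $\|u^n(0)\|_2\leq K$ and $\sup_{t\leq T}\|u^n(t)\|_p\geq R$. Fatou's lemma finishes the proof of (a).

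For (c), multiply \eqref{final} by $Z$, use $-Z\log Z\leq1$, and let $R\to\infty$. For $T\geq1$, this gives
\[
\E\Big[e^{U(u(0))}\,\frac1T\int_{T/4}^{3T/4}D(u(t))\,dt;\ \|u(0)\|_2\leq K,\ T_*=\infty\Big]\leq C .
\]
By Fatou's lemma, and since $K$ is arbitrary, $\liminf_{t\to\infty}D(u(t))<\infty$ almost surely on $\{T_*=\infty\}$. The sublevel sets of $D$ are compact, so the first assertion follows.

Finally, suppose that the global solutions form a measurable semiflow, and let $\mathcal G$ be the set of global data with $\|u\|_2\leq K$. Then $\rho(\mathcal G)\leq\Z_{K,1}<\infty$. The image of $\rho|_{\mathcal G}$ at time $t$ is carried by $\mathcal G$, is at most $\rho$ by Definition \ref{def}(iii), and has total weight $\rho(\mathcal G)$. It therefore equals $\rho|_{\mathcal G}$.
\end{proof}

\end{document}
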